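\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\nc}{\newcommand}
\nc{\BA}{\mathbb A}\nc{\BC}{\mathbb C}\nc{\BG}{\mathbb G}\nc{\BN}{\mathbb N}
\nc{\BP}{\mathbb P}\nc{\BZ}{\mathbb Z}
\nc{\CB}{\mathcal B}\nc{\CF}{\mathcal F}\nc{\CH}{\mathcal H}\nc{\CI}{\mathcal I}
\nc{\CJ}{\mathcal J}\nc{\CK}{\mathcal K}\nc{\CL}{\mathcal L}\nc{\CO}{\mathcal O}
\nc{\CP}{\mathcal P}\nc{\CQ}{\mathcal Q}\nc{\CR}{\mathcal R}\nc{\CS}{\mathcal S}
\nc{\CU}{\mathcal U}\nc{\CX}{\mathcal X}\nc{\CZ}{\mathcal Z}
\nc{\fb}{\mathfrak b}\nc{\fg}{\mathfrak g}\nc{\fn}{\mathfrak n}
\nc{\ft}{\mathfrak t}\nc{\fu}{\mathfrak u}\nc{\fI}{\mathfrak I}
\nc{\oR}{\mathring{\mathcal R}}\nc{\oA}{\mathring{\mathbb A}}
\nc{\hQ}{\widehat{\mathcal Q}}
\nc{\Ad}{\operatorname{Ad}}\nc{\CT}{\operatorname{CT}}\nc{\Fr}{\operatorname{Fr}}
\nc{\sgn}{\operatorname{sgn}}\nc{\Spec}{\operatorname{Spec}}
\nc{\Tor}{\operatorname{Tor}}\nc{\re}{\operatorname{Re}}

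\begin{document}
\title[]{Factorizable Sheaves and Quasimaps' Spaces in Mixed Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{}
Let $G$ be a split almost simple simply connected group with flag variety $\CB$,
set of simple coroots $I$ and Coxeter number $h$. Let $C=\BP^1$, with coordinate $x$.
Two families of projective varieties are indexed by $\BN[I]$: Drinfeld's spaces
$\CQ_\alpha$ of quasimaps from $C$ to $\CB$, and the spaces $C^\beta$ of $I$-coloured
divisors on $C$. Each family serves to realize modules over the small quantum group
$\fu$ of Langlands dual type. The first does so through semiinfinite flags
\cite{FM,ABBGM}, the second through factorizable sheaves \cite{BFS}.

We recall the second realization. Fix a prime $p>h$ and a Kummer local system $\CL$
of order $p$ on $\BG_m$. Write $\CL(\varphi)$ for its pull-back by a function $\varphi$.
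Let $\BA^\beta\subset C^\beta$ be the space of divisors $\sum i_jt_j$ on $\BA^1$, and let
$\oA^\beta$ be the part where the $t_j$ are distinct and nonzero. A coweight $\mu$ defines
the {\em master function}
$$\Phi_\mu=\prod_{j<l}(t_j-t_l)^{(i_j,i_l)}\prod_j t_j^{-(\mu,i_j)}.$$
Let $\CI^\beta_\mu$ be the $IC$ extension of $\CL(\Phi_\mu)\otimes\sgn$ from $\oA^\beta$ to
$\BA^\beta$. As $\beta$ varies, these form the factorizable sheaf of the simple
$\fu$-module $L(\mu)$ at a $p$-th root of unity. If $\mu=0$ and $\beta=p\alpha+2\rho$, the
local system has no monodromy at infinity. We then denote by $\CI^\beta$ its $IC$
extension to $C^\beta$.

\subsection{}
The cohomology $H^\bullet(C^{p\alpha+2\rho},\CI^{p\alpha+2\rho})$ is a weight space of
the semiinfinite cohomology of $\fu$. By comparing character formulas for $SL_n$,
Finkelberg and Kuznetsov found that it has the same Betti numbers as
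$H^\bullet(\CQ_\alpha,IC)$. In \cite[1.5]{FK} they name this coincidence as the origin
of their paper and ask for a direct explanation. They also point out an obstacle:
the Hodge structure is Tate on one side and not on the other.

We give such an explanation for every $G$. Both spaces are defined over $\BZ$. Let
$\Psi$ be the functor of nearby cycles at the prime $p$, from sheaves over $\BC$ to
sheaves over $k=\overline{\mathbb F}_p$ (see \ref{psi}).

\medskip
{\bf Theorem A.} {\em Let $\alpha\in\BN[I]$ and $\beta=p\alpha+2\rho$. There is a finite
morphism $\iota:\CQ_{\alpha,k}\to C^\beta_k$, linear in the Pl\"ucker coordinates and a
closed embedding over $\BA^\beta_k$, such that
$$\Psi(\CI^\beta)\simeq\iota_*IC(\CQ_{\alpha,k})\simeq\iota_*\Psi(IC(\CQ_{\alpha,\BC})).$$
Taking cohomology gives an isomorphism
$H^\bullet(C^\beta_\BC,\CI^\beta)\simeq H^\bullet(\CQ_{\alpha,\BC},IC)$.}
\medskip

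For $SL_2$ a quasimap is a pair of polynomials $(a,b)$, and $\iota$ sends it to the
divisor of $xa(x^p)-b(x^p)$. These are the solutions of $y''=0$ in characteristic $p$,
and $y''=0$ is the equation of the critical points of $\Phi_0$. The Hodge structures
cause no contradiction, because $\CL$ has wild bad reduction at $p$. Such a
specialization respects the grading but need not respect Hodge numbers.

\subsection{}
Theorem A follows from a local statement about all simple modules in all regular
blocks. For $w,v$ in the Weyl group $W$, let $\oR^\alpha_{w,v}$ be the space of maps
$g:C\to\CB$ of degree $\alpha$ with $g(0)\in BwB/B$ and $g(\infty)\in B_-vB/B$.
Let $\CR^\alpha_{w,v}$ be its closure among the quasimaps which have no defect at $\infty$
and satisfy the same condition there. It is a slice to one semiinfinite Schubert
stratum in the closure of another. It is empty unless $\alpha\in\BN[I]$.

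Let $\nu$ be a coweight with $0<\langle\theta,\nu\rangle<p$ for all positive roots
$\theta$. Let $e=\sum e_i$ be the principal nilpotent, and let $u_\nu\in N(k)$ be the
element with $\Ad_{u_\nu}\nu=\nu+e$. We view a quasimap as a polynomial map to
$\overline{G/N}$ and denote by $y_i$ the highest weight coordinates. Put
\begin{equation}\label{iota}
\iota(g)=\sum_{i\in I}i\cdot\operatorname{div}\,
y_i\bigl(u_\nu\,x^{\nu}g(x^p)\,x^{-w^{-1}\nu}\bigr).
\end{equation}

\medskip
{\bf Theorem B.} {\em Let $\mu=-w^{-1}\nu-\rho$ and $\beta\in\BN[I]$. Suppose that
\begin{equation}\label{link}
\beta=p\alpha+v^{-1}\nu-w^{-1}\nu
\end{equation}
for some $\alpha\in\BZ[I]$ and $v\in W$. Then $\iota$ is a closed embedding of
$\CR^\alpha_{w,v,k}$ into $\BA^\beta_k$, and
$$\Psi(\CI^\beta_\mu)\simeq\iota_*IC(\CR^\alpha_{w,v,k}).$$
If $\beta$ is not of this form, then $\Psi(\CI^\beta_\mu)=0$.}
\medskip

The pair $(\alpha,v)$ in \eqref{link} is unique. The sheaf $\CI^\beta_\mu$ depends only on
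$\mu$ modulo $p$, so the theorem covers every $\mu$ with $\mu+\rho$ regular modulo $p$.
Thus $\Psi$ carries the simple objects of one realization to the simple objects of the
other. The proof uses no representation theory of $\fu$, no weights, and no
computation of $IC$ stalks.

\subsubsection{}\label{cor}
By \cite[Part II]{BFS}, the stalk of $\CH^{-q}(\CI^\beta_\mu)$ at the origin is
$\Tor_q^{\fu^-}(\mathbf 1,L(\mu))_{\mu-\beta}$. Theorem B therefore has the following
consequence.

\medskip
{\bf Corollary.} {\em The space $\Tor_q^{\fu^-}(\mathbf 1,L(\mu))_{\mu-\beta}$ vanishes unless
\eqref{link} holds. If \eqref{link} holds, it is the stalk of
$\CH^{-q}IC(\CR^\alpha_{w,v,\BC})$ at the constant quasimap $vB$ with defect $\alpha\cdot0$.}
\medskip

The $IC$ stalks of semiinfinite Schubert varieties are given by the generic
Kazhdan--Lusztig polynomials \cite{FFKM}, so this is Lusztig's character formula for $\fu$
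in its cohomological form. That formula is known, by way of affine Lie algebras
\cite{KL,KT} or of coherent sheaves on the Springer resolution \cite{ABG}. Only the
proof, by a single specialization, is new.

\subsection{}
In section 2 we prove a stationary phase principle: $\Psi\CL(\varphi)$ lives on the
critical locus of $\varphi$ modulo $p$. Section 3 describes the boundary equation of
the spaces of quasimaps and its differential. In section 4 we show that $\Psi$ turns
the $IC$ sheaves twisted by this equation into untwisted ones, placed on the fixed
points of $\mu_p$. In section 5 we pass to configuration spaces by a Whittaker
transform and prove the theorems. Section 6 lists what remains open.

\subsection{}
Several ingredients have predecessors. Mukhin--Varchenko \cite{MV} and Frenkel \cite{Fr}
related critical points of master functions to Miura opers and flag varieties.
Wakabayashi \cite{Wa} studied the analogue in characteristic $p$. The concentration of
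the cohomology of a $p$-cyclic cover at critical points is familiar for curves, from the
work of Coleman and McCallum on Fermat curves \cite{CM}. Equalities between twisted and
untwisted $IC$ stalks go back to Lusztig; see \cite{LY}, and \cite{Ly1} for Drinfeld's
compactification. Fixed points of $\mu_p$ also occur in \cite{RW}, with coefficients of
characteristic $p$ and with a different functor.

The passage from zastava to factorizable sheaves by a Whittaker transform is due to
Gaitsgory; see \cite{G2,Ly2,BDF}, and \cite{Ya} for the Iwahori case.
Proposition \ref{ident} is a variant of their results, which we prove afresh.
Finally, \cite{G1} sketches a different route between quasimaps and semiinfinite
cohomology, through the Kazhdan--Lusztig equivalence and quantum Langlands duality.

\section{Nearby cycles of Kummer sheaves}

\subsection{Notations}\label{psi}
Let $\CO$ be the ring of Witt vectors of $k$ with a primitive $p$-th root of unity $\zeta$
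adjoined, and let $\varpi=\zeta-1$. We identify the algebraic closure of its fraction
field with $\BC$. Schemes are over $\CO$. Sheaves have coefficients in
$\Lambda=\overline{\mathbb Q}_\ell$, $\ell\ne p$. We extend $\CL(\varphi)$ by zero over the zeros
of $\varphi$. It does not change when $\varphi$ is multiplied by a nonzero constant or by
the $p$-th power of a unit.

We use two facts about the nearby cycles functor $\Psi:D^b_c(X_\BC)\to D^b_c(X_k)$.

$(\Psi1)$ It is $t$-exact, and it commutes with smooth pull-back, proper push-forward,
external products and Verdier duality \cite[\S4]{Il}.

$(\Psi2)$ Let $\BG_m$ contract an affine scheme $X$ onto its fixed locus $X^0$, and let
$q:X\to X^0$ be the limit map. On $\BG_m$-equivariant complexes, $\Psi$ commutes with $q_!$
and with $*$-restriction to $X^0$. This is the Corollary to Theorem B of \cite{Ri},
applied to the action and to its inverse.

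If $\varphi$ is semi-invariant, then $\CL(\varphi)$ is equivariant for the $p$-th power of
the action. So $(\Psi2)$ applies to it and to its $IC$ extension.

\subsection{Lemma}\label{phase}
{\em Let $X=\Spec R$ be flat and of finite type, and let $\varphi\in R[1/p]$. Let $\xi$ be an
$\CO$-derivation of $R$ such that $\xi\varphi=a\varphi$ with $a\in R$. Then $\Psi\CL(\varphi)$ is
supported on $\{a=0\}$.}

{\em Proof.} We may use finite coefficients. Let $R'$ be the $\varpi$-adic completion of
$R[s]$. The map $R\to R'$ is regular, so by Popescu's theorem it is a filtered colimit of
smooth maps. Hence the nearby cycles of $\CL(\varphi)$ on $\Spec R'$ are the pull-back $\CF$
of $\Psi\CL(\varphi)$ to $X_k\times\BA^1$.

The $\varpi$-adic valuation of $\varpi^{pm}/m!$ exceeds $(p-1)m$ for $m\ge1$. So
$\exp(\varpi^ps\xi)$ is an automorphism of $R'$, trivial modulo $\varpi$. It takes $\varphi$ to
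$\varphi\cdot(1+\varpi^pb)$, where $b\equiv sa\pmod\varpi$. The equation
$(1+\varpi z)^p=1+\varpi^pb$, divided by $\varpi^p$, defines a finite \'etale cover of $\Spec R'$
with reduction $z^p-z=sa$. Therefore $\CF$ is isomorphic to its tensor product with an
Artin--Schreier sheaf of the function $sa$. On a line $\{x_0\}\times\BA^1$ with $a(x_0)\ne0$,
the complex $\CF$ is constant and the Artin--Schreier sheaf is not. So $\CF$ vanishes
on that line. $\Box$

\subsection{Lemma}\label{morse}
{\em Let $X$ be smooth, and let $Y\subset X$ be a smooth closed subscheme of codimension $c$
with ideal $\fI$. Let $\varphi\in1+\fI^2$ have nondegenerate Hessian on the normal bundle of
$Y_k$. Then near $Y_k$ the complex $\Psi\CL(\varphi)[c]$ is a local system of rank one on $Y_k$.
This local system is constant if the Hessian is hyperbolic at the generic points of $Y_k$.}

{\em Proof.} First take $\varphi=1+z^2$ on $\BP^1$. The sheaf $\CL(\varphi)$ has nontrivial
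monodromy at three points, so its cohomology is one-dimensional and lies in degree 1.
Apply Lemma \ref{phase} to $(1+z^2)\partial_z$. Near infinity apply it to the function
$(1+s^2)s^{p-2}$ and to $s(1+s^2)\partial_s$, where $s=1/z$. We find that $\Psi\CL(\varphi)$ is
supported at $z=0$. Its stalk there is thus $\Lambda[-1]$.

In general, since $p$ is odd, Hensel's lemma gives \'etale locally generators
$z_1,\dots,z_c$ of $\fI$ with $\varphi=1+\sum z_j^2$. By smooth base change it suffices to treat
one example in each codimension. We take $\prod(1+z_j^2)$ on $\BA^c$ and use external products.

A hyperbolic form over a field containing $k$ is a sum of squares. In the hyperbolic
case the $z_j$ therefore exist on the henselization at a generic point of $Y_k$. So the
local system is generically constant, hence constant. $\Box$

\section{Quasimaps with Schubert conditions}

\subsection{Notations}
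\subsubsection{}
We fix opposite Borel subgroups $B=TN$ and $B_-=TN_-$, Chevalley generators $e_i,f_i$, and
lifts $\dot a$ of the elements $a\in W$. The simple root dual to $i$ is $i'$, and $2\rho$ is
the sum of the positive coroots. The invariant form has $(i,i)=2d_i$, with $d_i=1$ for
short coroots. Thus $(\lambda,i)=d_i\langle i',\lambda\rangle$ and $(e_i,f_i)=d_i$. A coweight
$\lambda$ is viewed as an element of $\ft$ and as a cocharacter $x^\lambda$ of the adjoint
torus. It also defines the character $(\lambda,\cdot)$ of $T$, written $t\mapsto t^{(\lambda)}$.

Since $p>h$, the prime $p$ divides neither the $d_i$ nor the order of the centre, and the
form is nondegenerate on $\fg_k$. Moreover $\operatorname{ad}e$ is injective on $\fn_{-,k}$
\cite[\S2]{Sp}. We call $\lambda$ {\em regular} if no root vanishes on it modulo $p$. Modulo
$p\BZ[I]$, a regular $\lambda$ is uniquely of the form $w^{-1}\nu$ with $\nu$ as in the Introduction.

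\subsubsection{}
For the standard facts on quasimaps see \cite{FM,BFGM}. The affine closure
$\overline{G/N}$ lies in the sum of the fundamental Weyl modules. For
$\gamma=\sum c_ii$ let $\hQ_\gamma$ be the scheme of polynomial maps $g=(g_i)$ from $\BA^1$ to
$\overline{G/N}$ with $\deg g_i\le c_i$, whose tuple $g(\infty)$ of top coefficients lies in $G/N$.
The group $G$ acts on the left and $T$ on the right. The quotient by $T$ is the part
of $\CQ_\gamma$ without defect at $\infty$. A {\em map} is a point without any defect. Put
$$\CZ^\gamma=\{g(\infty)=1\},\qquad \CS^\gamma_a=\{g(\infty)\in N_-\dot a\},\qquad
\CP^\gamma_a=\{g(0)\in N\dot aT\}.$$
So $\CZ^\gamma$ is the zastava space. With $U_a=\dot aN_-\dot a^{-1}$ we have
$\CS^\gamma_a=(U_a\cap N_-)\times\dot a\CZ^\gamma$, an affine scheme. The projection to $\CZ^\gamma$
identifies $\CS^\gamma_a\cap\CP^\gamma_a$ with the part of $\CZ^\gamma$ where no $y_i$ vanishes at 0.

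The scheme $\oR^\gamma_{\sigma,a}$ consists of the maps in $\CP^\gamma_\sigma\cap\CS^\gamma_a$.
Evaluation at 0 is $B_-$-equivariant on the smooth scheme of maps in $\CS^\gamma_a$, so it is
transversal to the $B$-orbits. Hence $\oR^\gamma_{\sigma,a}$ is smooth over $\CO$, of relative
dimension $2|\gamma|+\ell(\sigma)-\ell(a)$.

\subsubsection{}
We write $g\in\CS_1^\gamma$ as a $B_-$-valued rational function $g=ny$. Here $y=(y_i)$ is a tuple
of monic polynomials, and $n$ is $N_-$-valued and regular at $\infty$. The divisor of $y$ is
$\pi(g)\in\BA^\gamma$. Let $\phi_i$ be the coefficient of $f_i$ in $n$, and put
$\chi(g)=\sum d_i\phi_i(\infty)$.

Suppose that $\pi(g)=\sum i_jt_j$ has distinct points. Near $t_j$ we then have
$n=n_1\exp\bigl(r_jf_{i_j}/(x-t_j)\bigr)$ with $n_1$ regular, and the $(t_j,r_j)$ are coordinates on
$\CZ^\gamma$. By \cite[\S1]{BDF} the expression
\begin{equation}\label{F}
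F=\prod_jr_j^{d_{i_j}}\prod_{j<l}(t_j-t_l)^{(i_j,i_l)}
\end{equation}
defines a regular function on the irreducible variety $\CZ^\gamma_\BC$, which vanishes exactly at
the points with defect. (We order the points by colour.) Being a unit on the space of maps,
$F$ is $N$-invariant. So it extends to a $G$-invariant function on
$\hQ_{\gamma,\BC}=G\times^N\CZ^\gamma_\BC$, and \eqref{F} gives $F(gt)=t^{(\gamma)}F(g)$. On the smooth
$\CO$-scheme of maps, $F$ is locally a constant times a unit.

\subsection{}\label{sheaves}
For $g\in\CP_\sigma^\gamma$ define $\tau\in T$ by $g(0)\in N\dot\sigma\tau$, and put
$$\Theta=\Theta_{\sigma,\lambda}=F\cdot\tau^{(\lambda)}.$$

{\bf Definition.} $\CJ^\gamma_{\sigma,a}(\lambda)$ is the $IC$ extension of $\CL(\Theta)$ from
$\oR^\gamma_{\sigma,a,\BC}$ to $\CS^\gamma_{a,\BC}$. Similarly, $\CJ^\gamma$ is the $IC$ extension of $\CL(F)$
from the maps in $\CZ^\gamma_\BC$.

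For $M\gg0$ the action $g\mapsto s^{-\rho}g(s^{-M}x)s^{a^{-1}\rho+M\gamma}$ contracts $\CS^\gamma_a$ to
its {\em central point} $\dot ax^\gamma$. It preserves $\oR^\gamma_{\sigma,a}$, and $\Theta$ is
semi-invariant. By $(\Psi2)$, the sheaves $\CJ^\gamma_{\sigma,a}(\lambda)$ and
$\Psi\CJ^\gamma_{\sigma,a}(\lambda)$ have the same stalk at the central point. The same holds for
$\CJ^\gamma$ and for the untwisted $IC$ sheaves.

\subsection{}\label{fact}
We need a form of factorization which respects the conditions at 0 and $\infty$. Fix $a\in W$
and $\gamma=\gamma_1+\gamma_2$. Let $\CX$ classify $g\in\hQ_\gamma$ together with a decomposition
$y(\dot a^{-1}g)=y^1y^2$. Here $y^1$ is monic of degree $\gamma_1$, and $y^1,y^2$ define disjoint
divisors $D_1,D_2$ on $C$ of degrees $\gamma_1,\gamma_2$. The scheme $\CX$ is \'etale over $\hQ_\gamma$.
Let $\CX'$ be its open part where $0\notin D_2$, and $\CX''$ the open part where $0\notin D_1$.

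{\bf Lemma.} {\em There are open embeddings $g\mapsto(g^1,g^2)$,
$$\CX'\hookrightarrow\CS^{\gamma_1}_a\times\CP^{\gamma_2}_a,\qquad
\CX''\hookrightarrow(\CS^{\gamma_1}_a\cap\CP^{\gamma_1}_a)\times\hQ_{\gamma_2},$$
with the following properties.

a) The defect of $g$ is the sum of the defects of $g^1$ and $g^2$, and $g(\infty)\in N_-g^2(\infty)$.

b) Near $x=0$ we have $g=u(x)g^1y^2$ on $\CX'$, and $g=u(x)g^2y^1$ on $\CX''$. In both cases $u$ is
regular and $u(0)\in N$.

c) $F(g)=\pm F(g^1)F(g^2)\prod_{t_j\in D_1}y^2(t_j)^{(i_j)}$.

d) If $a=1$ and $g\in\CS_1^\gamma$, then $\chi(g)=\chi(g^1)+\chi(g^2)$.}

{\em Proof.} Let $\CU$ be the group of $U_a$-valued functions on $C-D_1-D_2$. We have $g=u\dot ay^1y^2$
with $u\in\CU$. Let $\CU_j\subset\CU$ consist of the functions regular off $D_j$, subject to the
following conditions. In both cases, elements of $\CU_1$ take their value at $\infty$ in $N_-$.
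For $\CX'$, elements of $\CU_2$ take their value at 0 in $N$. For $\CX''$, elements of $\CU_1$ do so.

Each root subgroup of $U_a$ is thus subject to exactly one vanishing condition. Partial
fractions and induction along the central series give unique decompositions
$\CU=\CU_2\CU_1=\CU_1\CU_2$. Write $u=\tilde u_2u_1=\tilde u_1u_2$ accordingly. Then
$u\mapsto(u_1,u_2)$ is a bijection $\CU\to\CU_1\times\CU_2$. Put $g^j=u_j\dot ay^j$, so that
$$g=\tilde u_2\,g^1y^2=\tilde u_1\,g^2y^1.$$
Hence $g$ is regular along $D_j$ if and only if $g^j$ is. This works over any base. It identifies
$\CX'$ and $\CX''$ with the loci of pairs having disjoint divisors, and it proves a) and b).

In the abelianization of $U_a$ we have $u=u_1+u_2$. This gives d), and shows that the residues
$r_j$ of $g$ are those of $g^1$ and $g^2$. So c) follows from \eqref{F} on the dense open set
where all points are distinct and finite. $\Box$

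\subsection{Corollary}\label{product}
{\em Let $g$ be a $k$-point of $\CS^\beta_v$ with defect $\gamma_0\cdot0+\sum_{j=1}^m\gamma_jx_j$, where the
$x_j$ are distinct and nonzero and $\gamma_1,\dots,\gamma_m\ne0$. Suppose that its normalization has degree
$\gamma$ and takes 0 to $BaB/B$. Then \'etale locally at $g$ there is a defect-preserving isomorphism
$$\CS^\beta_v\simeq\CS_a^{\gamma_0}\times\CZ^{\gamma_1}\times\dots\times\CZ^{\gamma_m}\times\oR^\gamma_{a,v}.$$
The first components of $g$ are $\dot ax^{\gamma_0}$ and the $(x-x_j)^{\gamma_j}$. The sheaf
$\CJ^\beta_{\sigma,v}(\lambda)$ corresponds to
$$\CJ^{\gamma_0}_{\sigma,a}(\lambda)\boxtimes\CJ^{\gamma_1}\boxtimes\dots\boxtimes\CJ^{\gamma_m}
\boxtimes\CJ^{\gamma}_{a,v}(\lambda+\gamma_0).$$
The same holds for the untwisted $IC$ sheaves.}

{\em Proof.} We first explain how to remove the cross term in \ref{fact}c. The point $g^1$ is
determined by $y^1$ and by the class of $u$ modulo left multiplication by functions regular
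near $D_1$. (For $\CX'$ these functions must also be regular at 0, with value in $N$.) Let
$\vartheta$ be a function with values in the adjoint torus, regular near $D_1$. For $\CX'$ assume
also that $\vartheta(0)=1$. Conjugation by $\dot a\vartheta^{-1}\dot a^{-1}$ acts on these classes. It
multiplies $r_j$ by $i_j'(\vartheta(t_j))$, hence $F(g^1)$ by $\prod\vartheta(t_j)^{(i_j)}$. It preserves
the defect, and for $\CX'$ also $Ng^1(0)$.

Choose $a_1\in W$ such that the normalization of $g$ takes $x_1$ to $\dot a_1N_-B/B$. Then
$y(\dot a_1^{-1}g)$ vanishes at $x_1$ to order exactly $\gamma_1$. Use $\CX''$ for $a_1$, and apply
$\vartheta=y^2x^\lambda$ to the first factor. By \ref{fact}b,c the function $\Theta$ becomes
$\pm F(g^1)\Theta(g^2)$, and the conditions at 0 and $\infty$ involve only $g^2$. Repeat this for
$x_2,\dots,x_m$.

Finally use $\CX'$ for $a$, with $\vartheta=y^2/y^2(0)$. Since $g^2(0)\in N\dot ay^2(0)$, the function
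$\Theta_{\sigma,\lambda}$ becomes $\pm\Theta_{\sigma,\lambda}(g^1)\Theta_{a,\lambda+\gamma_0}(g^2)$. The condition at 0
now involves only $g^1$, and the condition at $\infty$ only $g^2$. $\Box$

\subsection{}\label{var}
Each $\xi\in\fg[x]$ defines a vector field on $\CS_1^\gamma$ over $\CO$, as follows. Write
$\Ad_n^{-1}\xi=\xi_-+\xi_0+\xi_+$ for the triangular decomposition. Then
$(1+\epsilon\xi)g=n(1+\epsilon\xi_-)(1+\epsilon\xi_0)y$ in $\overline{G/N}$. We restore monicity by multiplying on
the right by $1-\epsilon\xi_0^{\rm pol}$, where $\xi_0^{\rm pol}$ is the polynomial part of $\xi_0$. We restore
regularity at $\infty$ by multiplying on the left by a unique element of $N_-[x]$ equal to 1 at $x=0$.

Let $B'=TN'$ be $B$ or $B_-$. On the scheme of maps in $\CS_1^\gamma$ with $g(0)\in N'\dot\sigma T$,
define $\tau$ and $\Theta$ as in \ref{sheaves}. The fields with $\xi(0)\in\fb'$ are tangent to this
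scheme. They span its tangent bundle, because $G\to G/N$ is smooth and $\BA^1$ is affine.
Let $\CT$ denote the constant term of the expansion at $\infty$, and put
$$A=xg'g^{-1}+\Ad_n\lambda-\sigma\lambda\ \in\ \fb_-[[x^{-1}]].$$
The coefficients of $A$ are regular functions on $\CS_1^\gamma$ over $\CO$.

{\bf Proposition.} {\em We have $\xi\chi=\CT(\xi,\Ad_ne)$ and $\xi\log F=-\CT(\xi,xg'g^{-1})$.
If $\xi(0)\in\fb'$, then $\xi\log\Theta=-\CT(\xi,A)$.}

{\em Proof.} The variation of $\chi$ is $\CT(\xi_-,e)$, which is the first formula. The point $g(0)$
moves to $(1+\epsilon\xi(0))g(0)(1-\epsilon\CT\xi_0)$. Hence
$\xi\log\tau^{(\lambda)}=\CT(\xi,\sigma\lambda-\Ad_n\lambda)$, and the third formula follows from the second.

It suffices to check the second formula over $\BC$ where the $t_j$ are distinct. Put
$S_j=\sum_{l\ne j}(i_j,i_l)/(t_j-t_l)$. By \eqref{F} and the residue theorem we must show that
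\begin{equation}\label{res}
d_{i_j}\,\xi r_j/r_j+S_j\,\xi t_j=-\operatorname{Res}_{t_j}(\xi,g'g^{-1})\,dx.
\end{equation}
Drop the index $j$. Put $z=x-t$, and write $n=n_1\exp(rf_i/z)$. Let $b(z)e_i$ and $H(z)$ be the
components of the regular function $\Ad_{n_1}^{-1}\xi$ along $e_i$ and $\ft$. Modulo regular terms,
$\xi_0$ equals $(rb/z)\,i$, and the coefficient of $f_i$ in $\xi_-$ equals
$-r^2b/z^2-r\langle i',H\rangle/z$. Therefore
$$\xi t=-rb(0),\qquad \xi r=-r^2b'(0)-r\langle i',H(0)\rangle.$$
On the other hand, the polar part of $\Ad_{n_1}^{-1}(g'g^{-1})$ is
$$\frac iz+\Bigl(\frac r{z^2}+\frac{rS}{d_iz}\Bigr)f_i.$$
So the residue in \eqref{res} is $d_i\langle i',H(0)\rangle+d_irb'(0)+rSb(0)$, as required. $\Box$

\section{The Frobenius embedding}

In this section $\lambda=w^{-1}\nu$ and $\sigma=w_0v^{-1}w$. Modulo $p\BZ[I]$, every pair
$(\lambda,\sigma)$ with $\lambda$ regular has this form. When \eqref{link} holds for this $v$, we put
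$$\Fr(g)=\dot w_0\dot v^{-1}x^\nu g(x^p)x^{-\lambda}\qquad(g\in\CS^\alpha_v).$$
This is the restriction of an injective linear map on Pl\"ucker coordinates. So it is a
closed embedding of $\CS_v^\alpha$ into a space of Laurent polynomials.

\subsection{Proposition}\label{open}
{\em If \eqref{link} fails for $v$ and every $\alpha$, then $\Psi\CJ^\beta_{\sigma,w_0}(\lambda)$ vanishes on
$\oR^\beta_{\sigma,w_0,k}$. If \eqref{link} holds, then $\Fr$ embeds $\oR^\alpha_{w,v}$ as a closed subscheme of
$\oR^\beta_{\sigma,w_0}$, and the restriction of $\Psi\CJ^\beta_{\sigma,w_0}(\lambda)$ to $\oR^\beta_{\sigma,w_0,k}$
is the constant perverse sheaf on the image.}

{\em Proof.} We translate by $\dot w_0^{-1}$. Then $\oR^\beta_{\sigma,w_0}$ becomes the scheme $X$ of maps
$z\in\CZ^\beta$ with $z(0)\in N_-\dot v^{-1}\dot wT$. Put $\eta=v^{-1}\nu$.

{\em Critical points.} Apply Proposition \ref{var} with $B'=B_-$ to $N_-\times X\subset\CS_1^\beta$,
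where $\Theta$ is pulled back from $X$. The critical scheme of $\Theta$ on $X_k$ is given by the condition
that $A=xz'z^{-1}+\Ad_n\lambda-\eta$ be a constant in $\fn_-$. The constant term of $A$ is
$\beta+\lambda-\eta\in\ft$. So there are no critical points unless \eqref{link} holds, and
Lemma \ref{phase} gives the first claim.

Assume \eqref{link}. The critical scheme is then $\{A=0\}$. This is the zero scheme of the vector
field of the action $z\mapsto s^{-\eta}z(sx)s^{\eta-\beta}$. In characteristic $p$ that zero scheme is the
fixed scheme of $\mu_p\subset\BG_m$. Let $Y=X^{\mu_p}$, taken over $\CO$. It is smooth because $\mu_p$ is
diagonalizable.

{\em Fixed points.} We show that $\Fr$ identifies $\oR^\alpha_{w,v}$ with $Y$. Both are reduced, so it
suffices to compare geometric points. A point $z$ is fixed exactly when
$\dot vz=x^\nu g(x^p)x^{-\lambda}$ for some map $g:\BG_m\to G/N$. Since $\nu$ is regular, the flag of
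$\dot vz(0)$ is then fixed by $T$, so it is $wB$. Near 0 we can thus write $\dot vz=u\dot wt$, with
$u\in U_w[[x]]$, $u(0)=1$ and $t\in T[[x]]$. Then $g(x^p)=(x^{-\nu}ux^\nu)\dot wt$.

The root coordinates of $x^{-\nu}ux^\nu$ are series in $x^p$, and $0<|\langle\theta,\nu\rangle|<p$. Hence the
$\theta$-coordinate of $u$ vanishes at 0 if and only if that of $x^{-\nu}ux^\nu$ is regular at 0 (for
$\theta>0$) or vanishes at 0 (for $\theta<0$). These conditions say that $g$ is regular at 0 and
$g(0)\in N\dot wT$. The argument is reversible. In the same way, $z(\infty)=1$ is equivalent to $g$
having degree $\alpha$ and $g(\infty)\in N_-\dot v$.

{\em The function on $Y$.} Put $\tilde g=\dot v^{-1}g\in\CS_1^\alpha$, so that $z=x^\eta\tilde g(x^p)x^{-\lambda}$.
Over $\BC$ we have
$$A=p\,\Ad_{x^\eta}\bigl((x\tilde g'\tilde g^{-1})(x^p)\bigr).$$
A tangent vector at $\tilde g$ has the form $\tilde\xi\tilde g$, with $\tilde\xi\in\fg[x]$ and
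$\Ad_{\dot v}\tilde\xi(0)\in\fb$. Its image is $\xi z$, where
$\xi=\Ad_{x^\eta}\tilde\xi(x^p)\in\ft+x\fg[x]$. By Proposition \ref{var},
$\xi\log\Theta=p\,\tilde\xi\log F$. So $\Theta\circ\Fr$ equals $F^p$ up to a locally constant factor.

{\em Conclusion.} The function $\Theta$ is semi-invariant and nonzero at the fixed points, so it is
$\mu_p$-invariant if $Y\neq\emptyset$. Locally along $Y$ we divide it by a constant and by the $p$-th power
of an invariant unit. We obtain an invariant function $\varphi$ equal to 1 on $Y$. The conormal bundle of
$Y$ has no invariants, so $\varphi\in1+\fI^2$. The Hessian is nondegenerate because the critical scheme is
$Y_k$. It pairs the $\mu_p$-weights $j$ and $-j$, which are distinct, so it is hyperbolic. Now apply
Lemma \ref{morse} near $Y_k$ and Lemma \ref{phase} elsewhere. $\Box$

\subsection{Theorem}\label{frob}
{\em a) If \eqref{link} holds for $v$, then
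$\Psi\CJ^\beta_{\sigma,w_0}(\lambda)\simeq\Fr_*IC(\CR^\alpha_{w,v,k})$. Otherwise
$\Psi\CJ^\beta_{\sigma,w_0}(\lambda)=0$.

b) For all $\alpha,w,v$ we have $\Psi IC(\CR^\alpha_{w,v,\BC})\simeq IC(\CR^\alpha_{w,v,k})$.}

{\em Proof.} a) By Proposition \ref{open} it suffices to show that the perverse sheaf
$\CF=\Psi\CJ^\beta_{\sigma,w_0}(\lambda)$ is the intermediate extension of its restriction to
$\oR^\beta_{\sigma,w_0,k}$. Verdier duality replaces $\CL$ by its inverse, so we need only check the strict
support condition on the complement.

Let $g$ be a point of the complement with $\CF_g\ne0$. We use the notation of Corollary \ref{product},
and call $(a,\gamma_0;\gamma_1,\dots,\gamma_m)$ the type of $g$. By that corollary and \ref{sheaves}, the stalk
$\CF_g$ is the tensor product of the following complexes.

The first is the stalk of $\CJ^{\gamma_0}_{\sigma,a}(\lambda)$ at the central point, taken over $\BC$. It lies
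in negative degrees, unless $\gamma_0=0$ and $a=\sigma$. In that case it lies in degree 0.

Next come the stalks of the $\CJ^{\gamma_j}$ at $x^{\gamma_j}$, also taken over $\BC$. These $IC$ sheaves are
invariant under translations of $x$, so the stalks lie in degrees $<-1$.

The last is a stalk of $\Psi\CJ^\gamma_{a,w_0}(\lambda+\gamma_0)$ on $\oR^\gamma_{a,w_0,k}$. The action
$g\mapsto tg\,a^{-1}(t)^{-1}$ of $T$ on the first factor fixes the central point, and multiplies $\Theta$
by $t^{(\sigma\lambda-a(\lambda+\gamma_0))}$. As the first stalk is nonzero, this character is divisible by $p$.
So $\lambda+\gamma_0$ is regular, and Proposition \ref{open} applies. The last stalk thus lies in degree $-d$,
where $d$ is the dimension of the support in the last factor.

Since $g\notin\oR^\beta_{\sigma,w_0}$, either $m>0$ or $(\gamma_0,a)\ne(0,\sigma)$. Hence $\CF_g$ lies in degrees
$<-m-d$. A nearby point of the same type is central in the first factor, and has the form
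$(x-x'_j)^{\gamma_j}$ in $\CZ^{\gamma_j}$. So the points of this type in the support of $\CF$ form a set of
dimension $m+d$. There are finitely many types, and the support condition follows.

b) The same argument applies to the untwisted sheaves. The last factor is smooth over $\CO$, so the
nearby cycles of its constant sheaf are constant. $\Box$

\section{The Whittaker transform}

\subsection{}\label{ts}
In this subsection and the next we use the classical topology over $\BC$. Given $\pi:X\to S$, a
function $\chi:X\to\BC$ and a complex $\CF$ on $X$, put
$$E(\CF)=\pi_!(\CF|_{\re\chi\ge0}).$$
Call $\CF$ {\em homogeneous} if $(\pi,\chi)_!\CF$ is locally constant along the fibres of
$S\times\BC^*\to S$. The following properties of the Fourier--Sato transform are standard.

{\bf Lemma.} {\em a) If $\CF$ is homogeneous and $p\nmid c$, then
$E(\CF)\simeq\pi_!\bigl(\CF\otimes\CL((1+\chi)^c)\bigr)$.

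b) If $\CF_1,\CF_2$ are homogeneous and we use $\chi_1+\chi_2$ on the product, then restriction gives
$E(\CF_1\boxtimes\CF_2)\simeq E(\CF_1)\boxtimes E(\CF_2)$.

c) If $\CF$ is a local system of rank one on $\BC^*$, $S$ is a point and $\chi$ is a nonzero multiple
of the coordinate, then $E(\CF)\simeq\Lambda[-1]$.}

{\em Proof.} a) The sheaf $\CL((1+\chi)^c)$ is trivial on $\re\chi\ge0$. On $\re\chi<0$ it has no
compactly supported cohomology.

b) The complement of $\{\re\chi_1,\re\chi_2\ge0\}$ in $\{\re(\chi_1+\chi_2)\ge0\}\subset\BC^2$ has two
components. Each is fibred in closed half-planes contained in $\BC^*$, and a closed half-plane has no
compactly supported cohomology.

c) This is the compactly supported cohomology of a closed half-plane with a boundary point removed. $\Box$

The action $g\mapsto s^{-\rho}gs^\rho$ contracts $\CS_1^\beta$ onto $\BA^\beta=\{n=1\}$, with limit map $\pi$.
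The function $\chi$ has weight 1 and $\Theta$ has weight $(\rho,\beta+\lambda-\sigma\lambda)$. So
$\CJ^\beta_{\sigma,1}(\lambda)$ is homogeneous.

\subsection{Lemma}\label{indep}
{\em For regular $\lambda$, the complex $E^\beta(\lambda):=E(\CJ^\beta_{\sigma,1}(\lambda))$ on $\BA^\beta$ does not depend on $\sigma$.}

{\em Proof.} Let $\hat\CJ_\sigma$ be the $IC$ extension to $\hQ_\beta$ of $\CL(\Theta)$ on the irreducible
variety of maps in $\CP_\sigma^\beta$. It is a simple perverse sheaf, equivariant for $B$ against the Kummer
sheaf of the character $(\sigma\lambda,\cdot)$. As $\CS_1^\beta\times T$ is open in $\hQ_\beta$, its restriction to
$\CS_1^\beta$ is $\CJ^\beta_{\sigma,1}(\lambda)[\dim T]$.

Let $s_i\sigma>\sigma$, and define $q:\BA^1\times\hQ_\beta\to\hQ_\beta$ by $q(s,g)=\exp(se_i)\dot s_ig$. The functor
$q_!(\Lambda[1]\boxtimes-)$ is convolution with the standard sheaf of $Bs_iB$. That sheaf is invertible, and it is
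clean because $p\nmid(\sigma\lambda,i)$ (see \cite[\S3]{LY}). So the functor is an equivalence. It is $t$-exact, since
$q$ is affine and $q_!=q_*$ here. It therefore takes $\hat\CJ_\sigma$ to a simple perverse sheaf. Restricting to
the maps in $\CP^\beta_{s_i\sigma}$, we see that this sheaf is $\hat\CJ_{s_i\sigma}$.

To compute $E$ of the convolution, split $\BA^1$ into $s=0$ and $s\ne0$. The sheaf $\dot s_i\hat\CJ_\sigma$ is
equivariant for $\exp(\BC f_i)$. This group preserves $\CS_1^\beta$ and $\pi$, and it translates $\chi$. So $s=0$
contributes nothing. For $s\ne0$ we have $\exp(se_i)\dot s_i\in\exp(f_i/s)\,i(\pm s)N$. The contribution is thus
$E$ of the external product of $\CJ^\beta_{\sigma,1}(\lambda)$ with a rank one local system on $\BC^*$ placed in degree
$-1$, taken for the function $\chi+d_i/s$. By Lemma \ref{ts}b,c this is $E(\CJ^\beta_{\sigma,1}(\lambda))$. $\Box$

\subsection{Proposition}\label{whit}
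{\em Theorem B holds with $E^\beta(\lambda)$, $\lambda=w^{-1}\nu$, in place of $\CI^\beta_\mu$.}

{\em Proof.} If \eqref{link} holds for some $v$, take $\sigma=w_0v^{-1}w$. Otherwise take any $\sigma$.
Put $\CJ=\CJ^\beta_{\sigma,1}(\lambda)$ and $m=(\rho,\beta+\lambda-\sigma\lambda)$. As $p\ge3$, there are positive integers
$c,\kappa$ prime to $p$ with $m+c+\kappa\equiv0\pmod p$. Put
$$\CK=\CJ\otimes\CL((1+\chi)^c)\ \text{ on }\CS^\beta_1,\qquad
\tilde\CK=\CJ\otimes\CL((s+\chi)^cs^\kappa)\ \text{ on }\CS^\beta_1\times\BA^1.$$
Then $E^\beta(\lambda)=\pi_!\CK$. If we give the coordinate $s$ weight 1, then $\tilde\CK$ is $\BG_m$-equivariant.
The action identifies $\{s\ne0\}$ with $\CS_1^\beta\times\BG_m$, and $\tilde\CK$ on this set with $\CK\boxtimes\Lambda$.

\subsubsection{The support}
For this step add to $\lambda$ a large multiple of $2p\rho$. Then $\tau^{(\lambda)}$ is a product of positive powers of
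extremal Pl\"ucker coordinates of $g(0)$. So $\Theta$ is regular on the closure of $\oR^\beta_{\sigma,1,\BC}$, and
vanishes exactly on its boundary. Let $X$ be the product of $\BA^1$ with the flat closure of $\oR^\beta_{\sigma,1}$ in
$\CS_1^\beta$. Up to shift, $\tilde\CK$ is a perverse quotient of $\CL(\Theta\cdot(s+\chi)^cs^\kappa)$ on $X_\BC$.

Apply Lemma \ref{phase} to $s(s+\chi)\partial_s$, and to $(s+\chi)\xi$ for all $\xi$ with $\xi(0)\in\fb$. By
Proposition \ref{var}, at a point of the support of $\Psi\tilde\CK$ we have
$$cs+\kappa(s+\chi)=0,\qquad (s+\chi)A-c\Ad_ne\ \text{ is a constant in }\fn.$$
If $s=0$, then $\chi=0$ and $\Ad_ne=e$, so $n=1$. Such a point is fixed by $\BG_m$. There $\Psi\tilde\CK$ vanishes by
$(\Psi2)$, because $\tilde\CK$ vanishes on $s=0$. Thus $\Psi\tilde\CK$ is zero along $s=0$.

Putting $s=1$, we see that on the support of $\Psi\CK$ we have $1+\chi=-c/\kappa$ and
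\begin{equation}\label{oper}
xg'g^{-1}+\Ad_n(\lambda+\kappa e)=\sigma\lambda+\kappa e.
\end{equation}

\subsubsection{The direct image}\label{direct}
Let $n_q\in\fn_-[[x^{-1}]]$ collect the root coordinates of $n$ of height $-q$. The component of \eqref{oper} of
height $1-q$ expresses $\kappa[n_q,e]$ as a polynomial in $xy'y^{-1}$, in $n_1,\dots,n_{q-1}$ and in
$xn_1',\dots,xn'_{q-1}$. Since $\operatorname{ad}e$ is injective on $\fn_-$, the coefficients of $n$ are polynomials in those
of $y$. So $\pi$ is a closed embedding on the scheme of solutions of \eqref{oper}. In particular $\pi_!\Psi\CK$ is
perverse.

Now apply $(\Psi2)$ to the limit map $\CS_1^\beta\times\BA^1\to\BA^\beta$. Both $\tilde\CK$ and $\Psi\tilde\CK$ vanish on
$s=0$, so
$$\Psi\pi_!\CK\otimes H^\bullet_c(\BG_m)\simeq\pi_!\Psi\CK\otimes H^\bullet_c(\BG_m).$$
Comparing perverse cohomology, we get $\Psi E^\beta(\lambda)\simeq\pi_!\Psi\CK$.

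\subsubsection{Linkage}\label{cell}
The constant term of \eqref{oper} is
\begin{equation}\label{const}
\Ad_{n(\infty)}(\beta+\lambda+\kappa e)=\sigma\lambda+\kappa e.
\end{equation}
Let $u\in N(k)$ be the element with $\Ad_u\sigma\lambda=\sigma\lambda+\kappa e$. By \eqref{const}, the Borel subalgebra
of the flag $u^{-1}n(\infty)B$ contains the regular element $\sigma\lambda\in\ft$. So this flag is $aB$ for some
$a\in W$, and $\beta+\lambda\equiv a^{-1}\sigma\lambda\pmod p$. If \eqref{link} fails for every $v$, this is impossible, and
$\Psi\CK=0$. If \eqref{link} holds, our choice of $\sigma$ forces $a=w_0$.

\subsubsection{Separation of variables}
Assume \eqref{link}, and let $M=N_-\cap Nw_0B=\oR^0_{w_0,1}$. We have shown that $\Psi\CK$ is supported in the open set
where $g(\infty)\in M$. This open set is isomorphic to $M\times\CS^\beta_{w_0}$, by $(u'\dot w_0t,z)\mapsto u'zt$. Moreover
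$\Theta(u'zt)=t^{(\beta+\lambda)}\Theta(z)$, and $\chi$ depends only on the point of $M$. So on this set
$$\CK=\CL(\varphi)[\dim M]\boxtimes\CJ^\beta_{\sigma,w_0}(\lambda),\qquad
\varphi=\Theta_{w_0,\beta+\lambda}\cdot(1+\chi)^c.$$

We have $w_0(\beta+\lambda)\equiv\sigma\lambda$. By Proposition \ref{var} in degree 0, the critical scheme of $\varphi$ on
$M_k\cap\{1+\chi\ne0\}$ is given by \eqref{const} with $\kappa'=-c/(1+\chi)$ in place of $\kappa$. Pairing this equation with
$\rho$ gives $\kappa'\chi=m$, so $\kappa'=\kappa$. Conversely, \eqref{const} gives $\kappa\chi=m$, and again $\kappa'=\kappa$.
So the critical scheme is the scheme of solutions of \eqref{const}. By the height argument of \ref{direct}, it is empty
or a reduced point. It is not empty, because for $H\in\ft$
\begin{equation}\label{refl}
\Ad_{\exp(\langle i',H\rangle f_i/\kappa)}(H+\kappa e)=s_iH+\kappa e.
\end{equation}
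By \ref{cell} the solution lies in $M$ and has the form $u\dot w_0t$.

This nondegenerate critical point lifts to $\CO$. By Lemma \ref{morse} and Theorem \ref{frob}a, the sheaf $\Psi\CK$ is the
direct image of $IC(\CR^\alpha_{w,v,k})$ under $g\mapsto u\Fr(g)t$. Composing with $\pi$, we obtain a closed embedding.
It is given by \eqref{iota} with $u_1=u\dot w_0\dot v^{-1}$ in place of $u_\nu$.

We have $\Ad_{u_1}\nu=\sigma\lambda+\kappa e$. By \eqref{refl} and rescaling, this element is $B_-$-conjugate to $\nu+e$. The
centralizer of $\nu$ in $G(k)$ is $T(k)$, as $\nu$ is interior to an alcove. Hence $u_1\in B_-u_\nu T$. The factor in $B_-$
does not change the divisors. The factor in $T$ acts by an automorphism of $\CR^\alpha_{w,v,k}$. This proves
Proposition \ref{whit}. $\Box$

\subsection{Proposition}\label{ident}
{\em For regular $\lambda$ we have $E^\beta(\lambda)\simeq\CI^\beta_{-\lambda-\rho}$.}

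{\em Proof.} We compute with $\sigma=1$. Let $\BA^\beta_*$ be the set of divisors avoiding 0. Over it our sheaf lives on
$\CS_1^\beta\cap\CP_1^\beta$, which is open in $\CZ^\beta$. There $n(0)=1$, so $\chi=\sum d_{i_j}r_j/t_j$ and
$\Theta=F\cdot y(0)^{(\lambda)}$. Apply $\vartheta=x^{-\rho}$ as in the proof of Corollary \ref{product}. It replaces $r_j$ by
$r_j/t_j$, and we get
\begin{equation}\label{away}
E^\beta(\lambda)|_{\BA^\beta_*}\simeq E'\otimes\CL\bigl(y(0)^{(\lambda+\rho)}\bigr).
\end{equation}
Here $E'=E(\CJ^\beta)$ is formed with the function $\sum d_{i_j}r_j$ on $\CZ^\beta$. The complex $E'$ is defined on all of
$\BA^\beta$, and it is equivariant under translations.

On the ordered cover of $\oA^\beta$, formula \eqref{F} presents $\CJ^\beta$ as $\CL(\Phi_0)[2|\beta|]$ times an external product
of nontrivial Kummer sheaves in the $r_j$. By Lemma \ref{ts}b,c each factor contributes $\Lambda[-1]$, so permutations act
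by the sign. Thus the Proposition holds over $\oA^\beta$.

We argue by induction on $\beta$, for all regular $\lambda$ at once. The case $\beta=0$ is trivial. Let $\Delta\subset\BA^\beta$ be
the small diagonal. A divisor outside $\Delta$ is a disjoint sum $D_1+D_2$ of nonzero divisors with $0\notin D_1$. Apply
Lemma \ref{fact} to $\CX''$ with $a=1$, and then Lemma \ref{ts}b. \'Etale locally, $E^\beta(\lambda)$ becomes
$E^{\gamma_1}(\lambda)\boxtimes E^{\gamma_2}(\lambda)$ tensored with a local system of rank one. By induction the Proposition holds
outside $\Delta$. It remains to show that the perverse cohomology of $E^\beta(\lambda)$ has no simple constituent supported in
$\Delta-\oA^\beta$.

By Proposition \ref{whit} and the exactness of $\Psi$, each constituent either is killed by $\Psi$, or has nearby cycles whose
support has dimension $\dim\oR^\alpha_{w,v,k}$.

The skyscraper at the origin is not killed. If it occurred, $\oR^\alpha_{w,v,k}$ would be finite and nonempty. Being stable
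under the contracting action, it would then be the central point. This gives $\alpha=0$, $v=w$ and $\beta=0$, a contradiction.

Any other constituent supported in $\Delta-\oA^\beta$ meets $\BA^\beta_*$, and it can exist only if $\beta\notin I$. By \eqref{away}
it yields a constituent of $E'$ supported on $\Delta$. By translation equivariance, that constituent is $\Lambda_\Delta[1]$. By
\eqref{away} again, $\Lambda_\Delta[1]$ is a constituent of $E^\beta(-\rho)$. It is not killed by $\Psi$. For $\lambda=-\rho$ we have
$\nu=\rho$ and $w=w_0$, so $2|\alpha|+\ell(w_0)-\ell(v)=1$. Then $\alpha=0$ and $v^{-1}=s_iw_0$ for some $i$. Hence
$\beta=\rho-s_i\rho=i$, a contradiction. $\Box$

\subsection{Proof of Theorem B and Corollary \ref{cor}}
Theorem B is the combination of Propositions \ref{whit} and \ref{ident}. Dilations contract $\BA^\beta$ to the origin, and
$\Phi_\mu$ is semi-invariant. By $(\Psi2)$, the sheaves $\CI^\beta_\mu$ and $\Psi\CI^\beta_\mu$ have the same stalk there. The map
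$\iota$ takes the central point $\dot vx^\alpha$ to the origin. By Theorem \ref{frob}b and \ref{sheaves}, the $IC$ stalks of
$\CR^\alpha_{w,v}$ at the central point agree over $k$ and over $\BC$. The Corollary follows. $\Box$

\subsection{Proof of Theorem A}
Take $\nu=\rho$, $w=w_0$ and $v=1$. Then $\mu=0$ and $\beta=p\alpha+2\rho$. The scheme $\CS_1^\alpha$ is open in $\CQ_\alpha$, and
$IC(\CR^\alpha_{w_0,1})$ is the restriction of $IC(\CQ_\alpha)$ to it.

For any $g\in\CQ_{\alpha,k}$ the expressions in \eqref{iota} are polynomials of degree at most $\beta$. Their top coefficients are
those of the $y_i(g)$. We claim that none of these polynomials is zero. The rational map $z=u_\rho x^\rho g(x^p)$ to $\CB$
satisfies $xz'=(\rho+e)z$. Suppose that it lies generically in $B_-aB/B$. Then $\rho+e$ is tangent to this orbit at $z$, so
$e+\fb_-$ meets $\fb_-+\Ad_{\dot a}\fb$. This forces $a=1$, which proves the claim.

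So \eqref{iota} defines a morphism $\iota:\CQ_{\alpha,k}\to C^\beta_k$ with $\iota^{-1}(\BA^\beta)=\CS_1^\alpha$. It is linear in the
Pl\"ucker coordinates. It therefore pulls back an ample line bundle to an ample one, and is finite. Hence
$\iota_*IC(\CQ_{\alpha,k})$ is the intermediate extension of its restriction to $\BA^\beta_k$.

The function $\Phi_0$ is a product of powers of discriminants and resultants of the binary forms $y_i$. It is thus
$SL_2$-invariant. Its degree in $y_i$ is $(i,\beta-2\rho)$, which is divisible by $p$. So $\CI^\beta$ is $SL_2$-equivariant, and by
smooth base change so is $\Psi\CI^\beta$. Every $SL_2$-orbit in $C^\beta_k$ meets $\BA^\beta_k$. Therefore $\Psi\CI^\beta$ is also the
intermediate extension of its restriction to $\BA^\beta_k$. Theorem B now gives
$\Psi\CI^\beta\simeq\iota_*IC(\CQ_{\alpha,k})$.

In the same way, every $(SL_2\times G)$-orbit in $\CQ_{\alpha,k}$ meets $\CS_1^\alpha$. So Theorem \ref{frob}b gives
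$\Psi IC(\CQ_{\alpha,\BC})\simeq IC(\CQ_{\alpha,k})$. Both $C^\beta$ and $\CQ_\alpha$ are proper over $\CO$, so $\Psi$ preserves their
global cohomology. $\Box$

\section{Conjectures}

We have treated simple objects, regular blocks, and roots of unity of prime order $p>h$. The following two refinements are
not proved here.

\subsection{}
{\bf Conjecture.} The functor $\Psi$ lifts to an equivalence between a regular block of the category of factorizable sheaves
and the category of Iwahori-monodromic perverse sheaves of finite length on the semiinfinite flag space over $k$.

Theorem B describes this functor on simple objects. The equivalence would be a geometric counterpart of the one obtained by
composing \cite{BFS} with \cite{ABBGM}.

\subsection{}
{\bf Conjecture.} As a Galois representation over the $p$-th cyclotomic field,
$H^\bullet(C^{p\alpha+2\rho},\CI^{p\alpha+2\rho})$ is the tensor product of $H^\bullet(\CQ_\alpha,IC)$ with a single algebraic Hecke
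character. That character would account for all the non-Tate Hodge numbers noticed in \cite{FK}.

\end{document}
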